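# The Adaptive Complexity of Unconstrained Submodular Maximization Is Θ(log 1/ε)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, how many rounds of value queries are needed to maximize a nonnegative submodular function on $n$ elements within a factor $1/2-\varepsilon$. The answer is $\Theta(\log\min\{n,1/\varepsilon\})$, including when $\varepsilon=0$. The upper bound improves exponentially on the previous $O(1/\varepsilon)$. To our knowledge, the lower bound is the first that exceeds a constant. We also show that the optimal ratio $1/2$ can be achieved, with no loss, in a constant *expected* number of rounds.

## 1. Introduction

In unconstrained submodular maximization we have a value oracle for a submodular function $f:2^{[n]}\to\mathbb R_{\ge0}$, where $n\ge2$. A randomized algorithm is a *$\rho$-approximation* if its output satisfies $\mathbb E f(S)\ge\rho\,\mathrm{OPT}$ for every such $f$, where $\mathrm{OPT}=\max f$. In the adaptive model of Balkanski and Singer [3], queries are submitted in rounds. Each round depends only on earlier answers and on random bits. Round bounds are worst-case unless stated otherwise.

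### Previous results

Feige, Mirrokni and Vondrák [8] obtained ratio $1/4$ with no queries and $1/3$ with one round. They also showed that any constant ratio above $1/2$ requires exponentially many queries. The double greedy algorithm of Buchbinder, Feldman, Naor and Schwartz [4] achieves $1/2$ in $n$ sequential steps.

Chen, Feldman and Karbasi [6], and independently Ene, Nguyen and Vladu [7], achieved $1/2-\varepsilon$ in $\tilde O(1/\varepsilon)$ rounds. The algorithms of [6] use either $O(1/\varepsilon)$ rounds of queries to the multilinear extension, or $O(\varepsilon^{-1}\log\varepsilon^{-1})$ rounds and $O(n\varepsilon^{-4}\log^3\varepsilon^{-1})$ queries to $f$. Recent work [1, 5] still quotes $O(1/\varepsilon)$ as the bound for this problem.

Li, Liu and Vondrák [10] proved that, for monotone maximization under a cardinality constraint, coming within $\varepsilon$ of the optimal ratio requires a number of rounds polynomial in $1/\varepsilon$. They asked whether a similar bound holds without constraints. They showed that if a random set has value at most $(1/2-\delta)\mathrm{OPT}$, then $O(1/\delta^2)$ rounds give ratio $1/2+\Omega(\delta^2)$. The worst-case complexity remained between a constant and $O(1/\varepsilon)$.

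### New results

**Theorem 1.** For every $\varepsilon\in(0,1/2)$ there is an algorithm with
$$\mathbb E f(S)\ge\left(\tfrac12-\varepsilon\right)\mathrm{OPT}+\tfrac14\big(f(\varnothing)+f([n])\big)$$
that uses $O(\log\varepsilon^{-1})$ rounds and $O(n\varepsilon^{-2}\log^4\varepsilon^{-1})$ value queries. Its expected number of rounds is at most $31$.

**Theorem 2.** There is a $(\frac12+\frac1{8n})$-approximation that uses $O(\log n)$ rounds and $O(n^4\log^4n)$ value queries. Its expected number of rounds is at most $32$. With $O(\log n)$ rounds and polynomially many queries, one can also find a set of value at least $\mathrm{OPT}/2$ with probability at least $1-e^{-n}$.

**Theorem 3.** There is an absolute constant $C$ with the following property. For all $r\ge1$ and $n\ge2^{Cr}$, there is a distribution over nonnegative submodular functions on $[n]$, all with $\mathrm{OPT}>0$, on which every algorithm with at most $r$ rounds and $q$ queries satisfies
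$$\Pr\left[f(S)>\left(\tfrac12-2^{-Cr}\right)\mathrm{OPT}\right]\le(q+1)e^{-\sqrt n}.$$

**Corollary 4.** There are constants $n_0,\varepsilon_0>0$ such that, for $n\ge n_0$ and $0\le\varepsilon\le\varepsilon_0$, the number of rounds necessary and sufficient for a $(1/2-\varepsilon)$-approximation is
$$\Theta\big(\log\min\{n,1/\varepsilon\}\big).$$
The upper bound uses polynomially many queries. The lower bound holds even with $e^{\sqrt n/2}$ queries.

### Techniques and credit

The algorithm follows a vector field that bounds the distance from ratio $1/2$ by a linear term minus a quadratic term. This bound adapts the double greedy comparison of [4]. Related linear comparisons appear in [2, 12], and a different quadratic gain appears in [10].

We apply the extragradient method [9, 11] to this field, but *dilate the iterate before each step*. The quadratic term pays for the dilation. Any persistent shortfall below $1/2$ then makes a bounded potential grow exponentially. All output probabilities stay in $[1/4,3/4]$, as in Trevisan's rounding for directed cuts [13].

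The lower bound uses the symmetry-gap idea of flattening a function near the points an algorithm can reach [8, 14]. As in [3, 10], it reveals one layer of information per round. The new ingredient is a bipartite graph whose sides stay hidden behind a sequence of increasingly informative bits.

The proofs are self-contained apart from Hoeffding's inequality. Throughout, we identify a set with its sign vector in $\{-1,1\}^n$.

## 2. The algorithm

### 2.1 A vector field

Let $G:[-1,1]^n\to\mathbb R_{\ge0}$ be twice continuously differentiable, with all second partial derivatives nonpositive. Thus $x\le x'$ implies $\nabla G(x)\ge\nabla G(x')$. Products and inequalities of vectors are coordinatewise.

Let $X=[-\frac12,\frac12]^n$. For $s\in X$ and $t\in[0,1]$, put $x_t^\pm=(1-t)s\pm t\mathbf 1$, and define
$$A(s)=\int_0^1\nabla G(x_t^-)\,dt,\qquad B(s)=-\int_0^1\nabla G(x_t^+)\,dt,$$
$$m=\frac{A+B}2,\qquad g=\frac{A-B}2,\qquad R=g-sm=\frac{(\mathbf 1-s)A-(\mathbf 1+s)B}{2}.$$
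Let $\mu=m(0)$, and use the seminorm $\|v\|^2=\sum_u\mu_uv_u^2$. The inner product $\langle\cdot,\cdot\rangle$ is the standard one. Fix $z\in\{-1,1\}^n$ and put
$$o=z/2\in X,\qquad V=\tfrac12G(z)+\tfrac14\big(G(-\mathbf 1)+G(\mathbf 1)\big).$$

**Lemma 5.** For all $s,s'\in X$ and $v\in\mathbb R^n$:

(a) $0\le\frac23\mu\le m(s)\le2\mu$ and $\sum_u\mu_u\le G(0)$.

(b) $V-G(s)\le\langle R(s),o-s\rangle-\frac23\|s\|^2$.

(c) $\langle R(s)-R(s'),v\rangle\le8\|s-s'\|\,\|v\|$.

*Proof.* (a) Let $D(t)=\frac12(\nabla G(-t\mathbf 1)-\nabla G(t\mathbf 1))\ge0$, so that $\mu=\int_0^1D$. The integrand $\frac12(\nabla G(x_t^-)-\nabla G(x_t^+))$ of $m(s)$ is nonnegative. Since $s\in X$, it is at most $D(\frac{1+t}2)$, and for $t\ge\frac13$ it is at least $D(\frac{3t-1}2)$. Integrating gives the bounds on $m(s)$.

Integration along the two segments gives $G(s)-G(-\mathbf 1)=\langle\mathbf 1+s,A\rangle$ and $G(s)-G(\mathbf 1)=\langle\mathbf 1-s,B\rangle$. Their average is
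$$G(s)-\tfrac12\big(G(-\mathbf 1)+G(\mathbf 1)\big)=\sum_u(m_u+s_ug_u).\tag{1}$$
At $s=0$ this gives $\sum_u\mu_u\le G(0)$.

(b) The point $(1-t)s+tz$ lies between $x_t^-$ and $x_t^+$. Integrating from $s$ to $z$ therefore gives
$$G(z)-G(s)\le\sum_{z_u=1}(1-s_u)A_u+\sum_{z_u=-1}(1+s_u)B_u=\sum_u(m_u-s_ug_u)+\langle R,z\rangle.$$
Subtract (1), divide by two, and use $g=R+sm$:
$$V-G(s)\le\langle R,o\rangle-\langle g,s\rangle=\langle R,o-s\rangle-\sum_um_us_u^2.$$
Now apply (a).

(c) The matrices $M^\pm=-\int_0^1(1-t)\nabla^2G(x_t^\pm)\,dt$ are symmetric and entrywise nonnegative. The Jacobian of $R$ is
$$R'=-\operatorname{diag}(m)-\operatorname{diag}\left(\tfrac{\mathbf 1-s}2\right)M^--\operatorname{diag}\left(\tfrac{\mathbf 1+s}2\right)M^+.$$
Integration by parts gives
$$M^-(\mathbf 1+s)=A-\nabla G(s),\qquad M^+(\mathbf 1-s)=B+\nabla G(s).$$
Since $\mathbf 1\pm s\ge\frac12\mathbf 1$, it follows that $(M^-+M^+)\mathbf 1\le4m$.

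Thus the entries of $R'$ are bounded in absolute value by those of the symmetric matrix $M=\operatorname{diag}(m)+\frac34(M^-+M^+)$, and $M\mathbf 1\le4m\le8\mu$. By Cauchy–Schwarz,
$$|v^{\mathsf T}R'v'|\le\sum_{u,u'}M_{uu'}|v_u||v'_{u'}|\le8\|v\|\,\|v'\|.$$
Integrate this along the segment from $s'$ to $s$. ∎

### 2.2 Extragradient with dilation

Let $\hat\mu\ge0$ be an estimate of $\mu$, and let $\hat R(s)$ denote an estimate of $R(s)$. For $a\in X$ and $h\in\mathbb R^n$, choose
$$P(a,h)\in\operatorname*{arg\,max}_{x\in X}\Big\{\tfrac18\langle h,x\rangle-\sum_u\hat\mu_u(x_u-a_u)^2\Big\}.$$
This is computed coordinatewise. When $\hat\mu_u>0$, coordinate $u$ is $\operatorname{clip}(a_u+h_u/(16\hat\mu_u))$, where clip is projection onto $[-\frac12,\frac12]$.

Set $\lambda=16/15$ and $s_0=0$, and iterate
$$a_t=\operatorname{clip}(\lambda s_t),\qquad b_t=P(a_t,\hat R(a_t)),\qquad s_{t+1}=P(a_t,\hat R(b_t)).\tag{2}$$
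Define the error of step $t$ to be
$$E_t=\|\hat R(a_t)-R(a_t)\|_1+\|\hat R(b_t)-R(b_t)\|_1+32\|\hat\mu-\mu\|_1,$$
where $\|\cdot\|_1$ is the unweighted $\ell_1$ norm.

**Lemma 6.** Let $\pi$ be the distribution on $\{0,\dots,T-1\}$ with $\pi_t$ proportional to $\lambda^{-t}$. Then
$$\sum_t\pi_tG(b_t)\ge V-\frac{G(0)}{\lambda^T-1}-\sum_t\pi_tE_t.$$

*Proof.* Optimality of $p=P(a,h)$ implies, for every $x\in X$,
$$\tfrac18\langle h,x-p\rangle\le\sum_u\hat\mu_u\left[(x_u-a_u)^2-(x_u-p_u)^2-(p_u-a_u)^2\right].$$
The bracket equals $2(x_u-p_u)(p_u-a_u)$. So replacing $\hat\mu$ by $\mu$ costs at most $2\|\hat\mu-\mu\|_1$. Replacing $h$ by $h'$ costs at most $\frac18\|h-h'\|_1$.

Write $s,a,b,s'$ for $s_t,a_t,b_t,s_{t+1}$, and let $\Phi(x)=\|o\|^2-\|o-x\|^2$. Apply the inequality with $(p,x)=(s',o)$ and with $(p,x)=(b,s')$, and add:
$$\tfrac18\langle R(b),o-b\rangle\le\Phi(s')-\Phi(a)-\|s'-b\|^2-\|b-a\|^2+\tfrac18\langle R(b)-R(a),s'-b\rangle+\tfrac18E_t.$$
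By Lemma 5(c),
$$\tfrac18\langle R(b)-R(a),s'-b\rangle\le\|b-a\|\,\|s'-b\|\le\|s'-b\|^2+\tfrac14\|b-a\|^2.$$
Together with Lemma 5(b), this gives
$$\tfrac18\big(V-G(b)-E_t\big)\le\Phi(s')-\Phi(a)-\left(\tfrac1{12}\|b\|^2+\tfrac34\|b-a\|^2\right).\tag{3}$$

We have $|s_u|\le|a_u|$ for all $u$. Hence, by Cauchy–Schwarz,
$$\|s\|^2\le(\|b\|+\|b-a\|)^2\le\tfrac{40}3\left(\tfrac1{12}\|b\|^2+\tfrac34\|b-a\|^2\right).$$
Clipping does not increase any coordinate's distance from $o$, so
$$\Phi(a)\ge\Phi(\lambda s)=\lambda\Phi(s)-\lambda(\lambda-1)\|s\|^2.$$
Since $\lambda(\lambda-1)=\frac{16}{225}<\frac3{40}$, inequality (3) yields
$$V-G(b_t)-E_t\le8\big(\Phi(s_{t+1})-\lambda\Phi(s_t)\big).$$

Multiply by $\lambda^{-t-1}$ and sum over $t<T$. The right side telescopes to
$$8\lambda^{-T}\Phi(s_T)\le8\lambda^{-T}\|o\|^2\le2\lambda^{-T}G(0).$$
Dividing by $\sum_{t<T}\lambda^{-t-1}=15(1-\lambda^{-T})$ proves the lemma. ∎

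### 2.3 Estimating the field in one round

For $x\in[-1,1]^n$, let $S_x$ contain each $u$ independently with probability $(1+x_u)/2$. The multilinear extension $F(x)=\mathbb E f(S_x)$ has nonpositive second partial derivatives. For an integer $k\ge1$ and $\gamma=2^{-k}$, we take
$$G(x)=F((1-\gamma)x).$$
Then $0\le G\le\mathrm{OPT}$. Also, every vertex $z$ satisfies
$$G(z)\ge(1-\gamma/2)^2f(z)\ge(1-\gamma)f(z).\tag{4}$$
To see this, move the positive coordinates of $z$ a fraction $\gamma/2$ of the way to $-1$, and then move the negative ones the same fraction of the way to $1$. Along each of the two lines, $F$ is concave and nonnegative.

Let $\Delta_u(S)=f(S\cup\{u\})-f(S\setminus\{u\})$. All $n$ values $\Delta_u(S)$ can be obtained from $n+1$ parallel queries, and
$$\partial_uG(x)=\tfrac{1-\gamma}2\,\mathbb E\Delta_u(S_{(1-\gamma)x}).$$

**Lemma 7.** For $p\in(0,\frac12]$ there are numbers $c_u$ with $\sum_uc_u\le4\,\mathrm{OPT}/p$ such that the following holds. If $S$ contains elements independently with probabilities in $[p,1-p]$, then $(\mathbb E\Delta_u(S)^2)^{1/2}\le c_u$ for all $u$.

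*Proof.* Let $S'$ and $S''$ be independent sets, each containing every element independently with probability $p/2$. We can couple them with $S$ so that $S'\cup S''\subseteq S$. The function $\phi_u=\max\{\Delta_u,0\}$ is nonincreasing, so
$$\mathbb E\phi_u(S)^2\le\mathbb E[\phi_u(S')\phi_u(S'')]=(\mathbb E\phi_u(S'))^2.$$
For $U=\{u\in S':\Delta_u(S')>0\}$, submodularity gives
$$\sum_{u\in S'}\phi_u(S')\le f(S')-f(S'\setminus U)\le\mathrm{OPT}.$$
The value $\phi_u(S')$ is independent of whether $u\in S'$. Hence $\sum_u\mathbb E\phi_u(S')\le2\,\mathrm{OPT}/p$.

The same argument applied to $S\mapsto f([n]\setminus S)$ bounds the negative parts of the $\Delta_u$. Add the two bounds. ∎

**Lemma 8.** Given $s\in X$ and $\xi\in(0,1)$, one round of $O(nk^3\xi^{-2})$ queries yields estimates of $R(s)$ and $m(s)$, each with expected $\ell_1$ error at most $\xi\,\mathrm{OPT}$. The estimate of $m(s)$ is nonnegative.

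*Proof.* Partition $[0,1]$ into $I_i=\{t:2^{-i-1}<1-t\le2^{-i}\}$ for $0\le i<k$, and $I_k=\{t:1-t\le2^{-k}\}$. Then $|I_i|\le2^{-i}$. For $t\in I_i$, every coordinate of $(1-\gamma)x_t^\pm$ has absolute value at most
$$1-\max\{\gamma,(1-t)/2\}\le1-2^{-i-2}.$$
So Lemma 7 applies throughout $I_i$ with $p=2^{-i-3}$.

Estimate the parts of $A$ and $B$ over each $I_i$ from $N$ independent samples. Each sample draws a uniform $t\in I_i$ and then the corresponding random set. By the second-moment bound, the expected $\ell_1$ error in each of $A$ and $B$ is at most
$$\sum_{i=0}^k2^{-i}\cdot\frac12\cdot\frac{4\cdot2^{i+3}\,\mathrm{OPT}}{\sqrt N}=\frac{16(k+1)\,\mathrm{OPT}}{\sqrt N}.$$
The coefficients of $A$ and $B$ in $R$ and $m$ have absolute value at most $3/4$. Thus $N=\lceil(24(k+1)/\xi)^2\rceil$ suffices. Replacing negative estimates of $m_u$ by zero does not increase the error. ∎

### 2.4 Proofs of Theorems 1 and 2

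*Proof of Theorem 1.* Set
$$k=\lceil\log_2(2/\varepsilon)\rceil,\qquad\xi=\varepsilon/70,\qquad T=\lceil\log_\lambda(1+1/\xi)\rceil.$$
The algorithm is:

1. Draw $J\sim\pi$.
2. Run (2) until $b_J$ is known. Use Lemma 8 once to obtain $\hat\mu$, and with fresh samples for each $\hat R$.
3. Output $S_{(1-\gamma)b_J}$.

Both $\mu$ and $R(a_0)=R(0)$ can be estimated in the first round, so there are $2J+1<2T$ rounds. The variable $J$ is a geometric variable of mean $15$ conditioned on being less than $T$. Hence $\mathbb E[2J+1]\le31$. The number of queries is $O(Tnk^3\xi^{-2})$.

For the analysis, continue the iteration for all $T$ steps, so that the iterates are independent of $J$. Take $z$ to be optimal for $f$. Lemma 8 gives $\mathbb E E_t\le34\xi\,\mathrm{OPT}$. By Lemma 6 and (4),
$$\mathbb E f(S)=\mathbb E G(b_J)\ge\tfrac12\mathrm{OPT}+\tfrac14\big(f(\varnothing)+f([n])\big)-(\gamma+35\xi)\mathrm{OPT}.$$
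Finally, $\gamma+35\xi\le\varepsilon$. ∎

*Proof of Theorem 2.* For every $u$, apply Theorem 1 with $\varepsilon=1/(8n)$ to $f_u(S)=f(S\cup\{u\})$ on $[n]\setminus\{u\}$. Perform these runs in parallel with the same $J$, obtaining sets $S_u$. In one more round, select the best of $\varnothing$ and the sets $S_u\cup\{u\}$. The round and query bounds follow from Theorem 1.

If $\varnothing$ is optimal, we are done. Otherwise, let $O$ be optimal. Nonnegative submodular functions are subadditive, so some $u\in O$ has $f(\{u\})\ge\mathrm{OPT}/n$. For this $u$ we have $\max f_u=\mathrm{OPT}$ and $f_u(\varnothing)\ge\mathrm{OPT}/n$. Therefore
$$\mathbb E f(S_u\cup\{u\})\ge\left(\tfrac12-\tfrac1{8n}+\tfrac1{4n}\right)\mathrm{OPT}.$$
Since $f\le\mathrm{OPT}$, the output has value at least $\mathrm{OPT}/2$ with probability at least $1/(4n)$. Taking the best of $4n^2$ independent parallel copies proves the last claim. ∎

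## 3. The lower bound

Notation in this section is independent of Section 2. Put $L=r+1$. Each element will receive a random label consisting of bits $y_1,\dots,y_L$ and a side $z\in\{-1,1\}$.

The hard function is approximately a bipartite cut function plus a small linear term in $y_1$. The cut between the two sides has value about $2$, and a random cut has value about $1$. Because $y_1$ is slightly correlated with $z$, the linear term benefits the hidden cut. On the sets the algorithm can find, its benefit is much smaller.

The difficulty is that queries chosen using $y_1$ could reveal $z$. We arrange that they reveal only $y_2$, whose correlation with $z$ is larger by a constant factor. Queries using $y_2$ then reveal only $y_3$, and so on.

All implicit constants below are absolute. We use an absolute constant $\theta\in(0,\frac14]$, fixed in Section 3.3.

### 3.1 The visible kernel

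Let $y$ be uniform in $\{-1,1\}^L$. Let $\mathcal V_j$ be the space of functions of $y_1,\dots,y_j$, and let $\Pi_j$ be conditional expectation given these bits. Write $a\otimes b$ for the kernel $(y,y')\mapsto a(y)b(y')$.

Consider the complete 4-ary tree of depth $L$, and let $|v|$ be the depth of node $v$.

**Lemma 9.** There are functions $p_v\in\mathcal V_{|v|}$ for all nodes, functions $d_{v,1},d_{v,2}\in\mathcal V_{|v|+1}$ for internal nodes, and a function $\zeta_L=\sum_{j=1}^L\alpha_jy_j$ with the following properties.

(i) At the root, $p_v=1$, $d_{v,1}=\theta y_1$ and $d_{v,2}=0$. The four children of any internal $v$ carry the functions $p_v\pm d_{v,1}\pm d_{v,2}$.

(ii) $|d_{v,i}|\le\theta p_v$ pointwise, and $\Pi_{|v|-1}d_{v,i}=0$ when $|v|\ge1$.

(iii) $\alpha_1=1$ and $\max|\zeta_L|=(1+50/\theta^2)^{L-1}$.

(iv) $\sum_{|v|=L}\mathbb E[p_v\phi]\,\mathbb E[\zeta_Lp_v\phi]=0$ for every $\phi\in\mathcal V_{L-1}$.

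*Proof.* Write $\zeta_j=\sum_{i\le j}\alpha_iy_i$. We construct the tree level by level, maintaining that
$$D_j(\phi):=4^{-j}\sum_{|v|=j}\mathbb E[p_v\phi]\,\mathbb E[\zeta_jp_v\phi]$$
vanishes on $\mathcal V_{j-1}$. For $j=1$ this holds because the terms from $1+\theta y_1$ and $1-\theta y_1$ cancel.

Suppose depth $j\ge1$ has been constructed. Put $M=\max|\zeta_j|$, $\alpha_{j+1}=50M/\theta^2$ and $\Pi=\Pi_{j-1}$. Let $p=p_v$ for a node of depth $j$, and let $\bar p\in\mathcal V_{j-1}$ be its parent's function. Then $\bar p/2\le p\le3\bar p/2$, so $\Pi p\le3p$. Define
$$q_{v,1}=\frac\theta8(p-\Pi p),\qquad b_{v,1}=\frac8\theta\,\zeta_jp,$$
$$q_{v,2}=\frac\theta{8M}\big(\zeta_jp-\Pi(\zeta_jp)\big),\qquad b_{v,2}=\frac{8M}\theta\,\Pi p.$$
These functions belong to $\mathcal V_j$ and satisfy
$$\Pi q_{v,i}=0,\qquad|q_{v,i}|\le\theta p/2,\qquad|b_{v,i}|\le24Mp/\theta.$$
Since $D_j(\Pi\phi)=0$, expanding $D_j(\phi)-D_j(\Pi\phi)$ gives
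$$D_j(\phi)=4^{-j}\sum_{|v|=j}\sum_{i=1}^2\mathbb E[q_{v,i}\phi]\,\mathbb E[b_{v,i}\phi].\tag{5}$$

Now set
$$d_{v,i}=q_{v,i}-\frac{y_{j+1}}{\alpha_{j+1}}\big(b_{v,i}+\zeta_jq_{v,i}\big).$$
We have $|b_{v,i}+\zeta_jq_{v,i}|\le25Mp/\theta$, so $|d_{v,i}|\le\theta p$. Moreover,
$$\Pi_jd_{v,i}=q_{v,i},\qquad\Pi_j(\zeta_{j+1}d_{v,i})=-b_{v,i},\qquad\Pi_j(\zeta_{j+1}p)=\zeta_jp.$$
The first identity completes (ii). For $\phi\in\mathcal V_j$, averaging over the four children cancels all cross terms and gives
$$D_{j+1}(\phi)=D_j(\phi)-4^{-j}\sum_{|v|=j}\sum_{i=1}^2\mathbb E[q_{v,i}\phi]\,\mathbb E[b_{v,i}\phi].$$
This is zero by (5). Finally, $\max|\zeta_{j+1}|=(1+50/\theta^2)M$. ∎

By (i) and (ii), $2^{-L}\le p_v\le2^L$ at every node. Also,
$$\frac14\sum_{v'\text{ child of }v}p_{v'}\otimes p_{v'}=p_v\otimes p_v+\sum_id_{v,i}\otimes d_{v,i}.\tag{6}$$
Define
$$K=4^{-L}\sum_{|v|=L}p_v\otimes p_v=1+\sum_{|v|<L}4^{-|v|}\sum_id_{v,i}\otimes d_{v,i}.\tag{7}$$
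Then $4^{-L}\le K\le4^L$. Every $d_{v,i}$ has mean zero, so $K$ has mean $1$ on a pair of independent arguments.

### 3.2 The hidden bipartition

Let $\beta=c\cdot1024^{-L}$, where $c>0$ is a sufficiently small absolute constant. Put
$$\alpha=\beta/\max|\zeta_L|,\qquad\zeta=\alpha\zeta_L.$$
Thus $|\zeta|\le\beta$ and $2^{-O(L)}\le\alpha\le\beta$.

A *label* is a pair $\omega=(y,z)$, where $y$ is uniform and $\Pr[z\mid y]=(1+z\zeta(y))/2$ for $z=\pm1$. The operators $\Pi_j$ extend to functions of labels. With $h=1/(z+\zeta)$ we have
$$\mathbb Ez=0,\qquad\mathbb E[zy_1]=\alpha,\qquad\mathbb E[h\mid y]=0.$$
A prime denotes evaluation at a second label $\omega'$. The function $h$ has the sign of $z$, and $|h|\le2$ and $|hh'-zz'|\le6\beta$.

From now on, $\Pi=\Pi_{L-1}$.

**Lemma 10.** There is a symmetric kernel $\Theta$ on labels, with $|\Theta|=O(\beta4^L)$, that is annihilated by $\Pi$ in either variable and has the following property. The kernel
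$$K_*=(1-hh')K+\Theta$$
has mean $1$, vanishes when $z=z'$, and is at least $4^{-L}$ when $z\ne z'$.

*Proof.* Let $D=(\zeta+\zeta')K$. By Lemma 9(iv), the quadratic form of this symmetric kernel vanishes on $\mathcal V_{L-1}$. Hence $(\Pi\otimes\Pi)D=0$. Set
$$N=\tfrac12\big((I+\Pi)\otimes(I-\Pi)\big)D.$$
Then $N+N^{\mathsf T}=D$ and $|N|=O(\beta4^L)$, and $\Pi$ annihilates $N$ in its second variable. Define
$$\Theta=-hN-h'N^{\mathsf T}+hh'\big(\zeta'N+\zeta N^{\mathsf T}-\zeta\zeta'K\big).$$
This kernel is symmetric and has the stated size. Each term is annihilated by $\Pi$ in either variable, by the property of $N$ or by $\mathbb E[h\mid y]=0$. In particular, $K_*$ has the same mean as $K$.

If $z=z'$, then $1/h=z+\zeta$ and $1/h'=z+\zeta'$ give
$$\frac{K_*}{hh'}=z\big((\zeta+\zeta')K-N-N^{\mathsf T}\big)=0.$$
If $z\ne z'$, then $K_*\ge(2-6\beta)4^{-L}-O(\beta4^L)\ge4^{-L}$. ∎

For each of the $2^{L+1}$ labels $\omega$, let $e_\omega=\mathbf 1_\omega-\Pi\mathbf 1_\omega$, where $\mathbf 1_\omega$ is its indicator. Then $|e_\omega|\le1$ and $\Pi e_\omega=0$. Applying $I-\Pi$ to expansions in indicators gives
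$$hp_v=\sum_\omega(hp_v)(\omega)\,e_\omega,\qquad\Theta=\sum_{\omega,\omega'}\Theta(\omega,\omega')\,e_\omega\otimes e_{\omega'}.\tag{8}$$

### 3.3 Flattening while preserving submodularity

Give the $n$ elements independent labels $\omega_1,\dots,\omega_n$. For a function $a$ of a label and $s\in[-1,1]^n$, write
$$a[s]=\frac1n\sum_ua(\omega_u)s_u.$$
By the *Hessian* of a function of $s$ we mean $\frac{n^2}2\nabla^2$ of that function. We view kernels as matrices by evaluating them at $(\omega_u,\omega_{u'})$. Thus $a[s]^2$ has Hessian $a\otimes a$. All matrix inequalities are entrywise.

Fix a smooth even function $\chi:\mathbb R\to[0,1]$ that equals $1$ on $[-1,1]$ and $0$ outside $(-2,2)$.

**Lemma 11.** There is an absolute constant $C_0$ such that the following holds. Let $a_1,\dots,a_k$ be functions of a label, let $w_1,\dots,w_k>0$, and put $\sigma=\sum_l|a_l|/w_l$. For all $i,j$, the Hessian of
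$$a_i[s]\,a_j[s]\prod_l\chi(a_l[s]/w_l)$$
is bounded in absolute value by $C_0w_iw_j\,\sigma\otimes\sigma$.

*Proof.* In the variables $t_l=a_l[s]/w_l$, the function is $w_iw_j$ times $t_it_j\prod_l\chi(t_l)$. The latter is a product of univariate factors, each equal to $\chi$, $t\chi$ or $t^2\chi$. In any second partial derivative, all but at most four factors are undifferentiated copies of $\chi$. So these derivatives are bounded independently of $k$. Apply the chain rule. ∎

Fix $\theta\le\frac14$ so that $(2+32C_0)\theta^2\le\frac12$.

Let $\mathcal D_v$ be the list $(d_{v,1},d_{v,2})$ if $v$ is internal, and the single function $\theta hp_v/2$ if $v$ is a leaf. In both cases, each $d\in\mathcal D_v$ satisfies $|d|\le\theta p_v$, and $\Pi_{|v|-1}d=0$ if $|v|\ge1$.

Let $w\in(0,1)$ be a width to be chosen later, and put
$$w_{j,l}=3^j16^lw,\qquad W=4\cdot48^Lw/\theta.$$
Write $v'\succeq v$ if $v'$ is $v$ or a descendant of $v$. For internal $v$, define the cutoff
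$$\chi_v(s)=\prod_{v'\succeq v}\ \prod_{d\in\mathcal D_{v'}}\chi\big(d[s]/w_{|v|,|v'|}\big),$$
and define $\chi_*(s)=\prod_\omega\chi(e_\omega[s]/w)$.

Define $\psi$ by $\psi(0)=\psi'(0)=0$ and $\psi''(t)=2(1-\chi(t/W))$. Then $\psi=\psi''=0$ on $[-W,W]$. Everywhere, $0\le\psi''\le2$ and $|\psi(t)-t^2|\le4W|t|$. Finally, set
$$\begin{aligned}Q(s)={}&1[s]^2+\sum_{|v|<L}4^{-|v|}(1-\chi_v(s))\sum_{d\in\mathcal D_v}d[s]^2-4^{-L}\sum_{|v|=L}\psi\big((hp_v)[s]\big)\\&+(1-\chi_*(s))\sum_{\omega,\omega'}\Theta(\omega,\omega')\,e_\omega[s]\,e_{\omega'}[s].\end{aligned}\tag{9}$$

If the cutoffs are replaced by $0$ and $\psi(t)$ by $t^2$, then by (7) and (8) this becomes
$$Q_*(s)=n^{-2}\sum_{u,u'}K_*(\omega_u,\omega_{u'})s_us_{u'}.$$
A cutoff is nonzero only where the linear forms it multiplies have size at most $2^{O(L)}w$. Together with the bound on $|\psi(t)-t^2|$, this gives
$$|Q(s)-Q_*(s)|\le2^{O(L)}w\qquad\text{for all }s\in[-1,1]^n.\tag{10}$$

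**Lemma 12.** For every labeling and every $s$, the Hessian of $Q$ is entrywise nonnegative.

*Proof.* We first bound the terms containing cutoffs. Let $v$ be internal, of depth $j$. It has at most $4^i$ descendants $v'$ at distance $i$, each with $p_{v'}\le2^ip_v$. For the forms in $\chi_v$, the function $\sigma$ of Lemma 11 therefore satisfies
$$\sigma\le\sum_{i\ge0}\frac{2\cdot4^i\cdot\theta2^ip_v}{16^iw_{j,j}}=\frac{4\theta p_v}{w_{j,j}}.$$
So the Hessian of $(1-\chi_v)\sum_{d\in\mathcal D_v}d[s]^2$ is bounded in absolute value by
$$(2+32C_0)\theta^2\,p_v\otimes p_v\le\tfrac12\,p_v\otimes p_v.\tag{11}$$
For $\chi_*$ we have $\sigma\le2^{L+1}/w$. The last sum in (9) has $4^{L+1}$ terms, with coefficients $O(\beta4^L)$. Hence the second line of (9) has Hessian entries of size $O(\beta64^L)$.

Now fix $s$. Call an internal node $v$ *quiet* if $|d[s]|\le2w_{|v|,|v'|}$ for all $v'\succeq v$ and $d\in\mathcal D_{v'}$.

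- If $v$ is not quiet, then $\chi_v=0$ in a neighborhood of $s$.
- If $v$ is quiet, then its proper descendants contribute nothing to the Hessian. An internal descendant has cutoff $1$ near $s$, because $2w_{j,l}<w_{j+1,l}$. A leaf descendant $v'$ has $|(hp_{v'})[s]|\le W$.

On each root-to-leaf path, take the first node that is quiet or is a leaf. Let $\mathcal F$ be the set of these nodes. By (6), the term $1[s]^2$ and the terms of the proper ancestors of $\mathcal F$ together have Hessian $\sum_{v\in\mathcal F}4^{-|v|}p_v\otimes p_v$. By (11), the Hessian of the first line of (9) is thus at least
$$\sum_{v\in\mathcal F,\ |v|<L}\frac{4^{-|v|}}2\,p_v\otimes p_v+\sum_{v\in\mathcal F,\ |v|=L}4^{-L}(1-t_vhh')\,p_v\otimes p_v,\tag{12}$$
where $t_v=\frac12\psi''((hp_v)[s])\in[0,1]$. Fix an entry of the Hessian. There are two cases.

*Case 1: some $v\in\mathcal F$ is internal, or is a leaf with $t_vhh'\le0$.* This node contributes at least $16^{-L}/2$ to (12). Since $hh'\le1+6\beta$, the other nodes contribute at least $-6\beta4^L$ in total. Including the second line of (9), the entry is at least $16^{-L}/2-O(\beta64^L)$. This is nonnegative by the choice of $\beta$.

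*Case 2: $\mathcal F$ consists of all the leaves, every $t_v$ is positive, and $hh'>0$.* Then $z=z'$, and $|(hp_v)[s]|>W$ for every leaf. If all $|e_\omega[s]|$ were at most $2w$, then (8) would give $|(hp_v)[s]|\le8\cdot4^Lw\le W$. Hence $\chi_*$ vanishes near $s$, and the second line of (9) has Hessian $\Theta$. Since $t_v\le1$, the entry is at least
$$(1-hh')K+\Theta=K_*=0.\qquad∎$$

### 3.4 The hard function

Let $\delta=\theta\alpha/6$, so that $2^{-O(L)}\le\delta\le\beta$. Define, for $s\in\{-1,1\}^n$,
$$f(s)=1+\delta^2+2\delta\theta\,y_1[s]-Q(s).\tag{13}$$
By Lemma 12, the right side has nonpositive second partial derivatives on $[-1,1]^n$. Integrating over two-dimensional faces shows that $f$ is submodular.

Call a labeling *typical* if the empirical frequency of every label is within $w$ of its probability. By Hoeffding's inequality, this fails with probability at most $2^{L+2}e^{-2nw^2}$. Choose
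$$w=\delta^22^{-C_1L}$$
for a sufficiently large absolute constant $C_1$. Then $w\ge2^{-O(L)}$.

**Lemma 13.** For every typical labeling, $f\ge0$ and $\mathrm{OPT}\ge2+12\delta^2$.

*Proof.* Write $\eta$ for error terms of size at most $2^{O(L)}w$, with the implicit constant independent of $C_1$. We take $C_1$ large enough that the total error in each estimate below is at most $\delta^2$.

Let $s^*$ be the vector whose $u$-th coordinate is the side $z_u$ of element $u$. Typicality gives
$$Q_*(\mathbf 1)=1+\eta,\qquad z[\mathbf 1]=\eta,\qquad y_1[\mathbf 1]=\eta,\qquad y_1[s^*]=\alpha+\eta.$$
Since $K_*$ vanishes within each side, $Q_*(s^*)=-Q_*(\mathbf 1)$. By (10),
$$f(s^*)\ge2+2\delta\theta\alpha=2+12\delta^2.$$

For any sign vector $s$, put $\bar s=1[s]$. Lemma 10 gives $K_*\ge\frac124^{-L}(1-zz')$. Hence
$$\begin{aligned}Q_*(\mathbf 1)-Q_*(s)&\ge\frac{4^{-L}}{2n^2}\sum_{u,u'}(1-z_uz_{u'})(1-s_us_{u'})\\&=\frac{4^{-L}}2\left(1-z[\mathbf 1]^2-\bar s^2+z[s]^2\right)\ge\frac{4^{-L}}2(1-\bar s^2)-|\eta|.\end{aligned}$$
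Comparing $s$ with the nearer of $\mathbf 1$ and $-\mathbf 1$ gives
$$|y_1[s]|\le1-|\bar s|+|\eta|\le1-\bar s^2+|\eta|.$$
Since $2\delta\theta\le4^{-L}/2$, equations (10) and (13) give $f(s)\ge\delta^2-|\eta|\ge0$. ∎

### 3.5 Each round reveals one bit per element

Let $0\le k\le L-1$. The *$k$-hidden functions* are the $e_\omega$ and the members of $\mathcal D_v$ for $|v|>k$. There are $2^{O(L)}$ of them. Each such function $a$ satisfies $|a|\le2^L$ and $\Pi_ka=0$.

Call $s$ *$k$-blind* if $|a[s]|\le w$ for every $k$-hidden $a$. Define $f_k$ by making two changes to (9) and (13):

- Delete the terms of all nodes of depth greater than $k$, and delete the second line of (9).
- In the remaining cutoffs, replace the factors belonging to nodes of depth greater than $k$ by $1$.

**Lemma 14.** The function $f_k$ depends only on the bits $y_1,\dots,y_{k+1}$ of the elements. It satisfies $f_k\le1+3\delta^2$, and $f_k(s)=f(s)$ for every $k$-blind $s$.

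*Proof.* The first claim holds because $\mathcal D_v\subseteq\mathcal V_{k+1}$ for $|v|\le k$.

If $s$ is $k$-blind, every replaced factor equals $1$. Also, $\chi_*=1$, $\chi_v=1$ for internal $v$ with $|v|>k$, and every $\psi$ term vanishes because $2w/\theta\le W$. Thus $f_k(s)=f(s)$.

All remaining terms of (9) are nonnegative. With $x=\theta y_1[s]$, the root term is at least $x^2-4w^2$. Therefore
$$f_k(s)\le1+\delta^2+2\delta x-x^2+4w^2\le1+3\delta^2.\qquad∎$$

*Proof of Theorem 3.* The hard distribution is that of $f$, conditioned on a typical labeling. It suffices to consider deterministic algorithms. Extend the algorithm to arbitrary sequences of answers in any way that respects its round and query limits.

First draw the labels without conditioning. Simulate the algorithm, answering round $k+1$ with $f_k$ for $k=0,\dots,r-1$. By Lemma 14 and induction, the queries of round $k+1$ depend only on the first $k$ bits of the elements. The output depends only on the first $r=L-1$ bits.

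Condition on the first $k$ bits of all elements, and let $s$ be determined by them. For a $k$-hidden $a$, the variables $a(\omega_u)s_u$ are independent, have mean zero, and are bounded by $2^L$. Hoeffding's inequality gives
$$\Pr\big[|a[s]|>w\big]\le2\exp\left(-\frac{nw^2}{2\cdot4^L}\right).$$
So, except with probability
$$(q+1)\,2^{O(L)}\exp\big(-n2^{-O(L)}\big),\tag{14}$$
for every $k$ all simulated queries in round $k+1$ are $k$-blind, and the simulated output is $r$-blind.

In that event, induction over the rounds shows that the real execution on $f$ equals the simulation. Its output then has value at most $1+3\delta^2$. If the labeling is also typical, Lemma 13 gives
$$\frac{f(S)}{\mathrm{OPT}}\le\frac{1+3\delta^2}{2+12\delta^2}\le\frac12-\delta^2.$$

Take $C$ sufficiently large. Since $L\le2r$ and $n\ge2^{Cr}$, we then have $\delta^2\ge2^{-Cr}$, the labeling is typical with probability at least $\frac12$, and (14) is at most $\frac12(q+1)e^{-\sqrt n}$. Conditioning on typicality at most doubles the failure probability. ∎

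## 4. Proof of Corollary 4

For the upper bound, use Theorem 1 if $\varepsilon\ge1/n$, and Theorem 2 otherwise.

For the lower bound, suppose that $n\ge\max\{n_0,2^{Cr}\}$ and $q\le e^{\sqrt n/2}$. For large $n_0$,
$$(q+1)e^{-\sqrt n}\le\frac1{2n}\le2^{-Cr-1}.$$
Since $f(S)/\mathrm{OPT}\le1$, Theorem 3 shows that every $r$-round algorithm has expected ratio at most
$$\tfrac12-2^{-Cr-1}\tag{15}$$
on some instance. Take
$$r=\left\lfloor\frac{\log_2\min\{n,1/\varepsilon\}-2}{C}\right\rfloor,$$
which is at least $1$ for suitable $n_0$ and $\varepsilon_0$. Then $n\ge2^{Cr}$ and $\varepsilon\le2^{-Cr-2}$, so $r$ rounds do not suffice. ∎

**Remark.** The number of rounds in Theorem 2 has a geometric tail, and this is optimal up to the base of the exponent. Stopping an algorithm after $r$ rounds lowers its expected ratio by at most the probability that it would have continued. So by (15), under the same assumptions on $n$ and $q$, every $\frac12$-approximation exceeds $r$ rounds with probability at least $2^{-Cr-1}$ on some instance.
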